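\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\tilde{\mathbb E}}
\newcommand{\Sym}{\mathbb S^d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\normf}[1]{\lVert#1\rVert_{\mathrm F}}
\newcommand{\iprod}[1]{\langle#1\rangle}
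\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\poly}{poly}

\title{Hanson--Wright Is Enough: A Comparison Theorem for Quadratic Forms\\ and Robust Covariance Estimation Without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study robust covariance estimation when nothing is known about the distribution except \emph{concentration}. We show that the Hanson--Wright inequality alone, with no elliptical symmetry, independence or Poincar\'e inequality, gives the Gaussian error rate, and we determine the computational cost.

Our main result is a comparison theorem. An isotropic vector $x$ satisfies the Hanson--Wright inequality if and only if, for a dimension-free constant $K$,
\[
\E F(xx^\top-\Id)\le \E F\big(K(gg^\top-g'g'^\top)\big)\qquad\text{for every convex }F,
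\]
where $g,g'$ are independent standard Gaussian vectors. This is the analogue for quadratic forms of Talagrand's sub-Gaussian comparison theorem. It implies that the sample covariance of $x$ is, up to a constant, as accurate as the Gaussian one \emph{in every norm}, and that the higher moments of quadratic forms in $x$ have sum-of-squares certificates.

As an application, for even $t\le\log(1/\e)$ and an $\e$-corrupted sample of size $n=\tilde O(d^t+d^2/\e^2)$ from any Hanson--Wright distribution, we compute in time $\poly(n)$ an estimator with
\[
\normf{\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-\Id}\le O(t\,\e^{1-1/t}).
\]
For $t\approx\log(1/\e)$ this is the optimal error $O(\e\log(1/\e))$, in quasi-polynomial time. A statistical query lower bound shows that the exponent of $d^t$ is optimal. For arbitrary sub-Gaussian distributions we obtain, in polynomial time, error $O(\e)$ in all but $O(1/\e)$ directions. We also estimate the scatter matrix of heavy-tailed scale mixtures of Hanson--Wright vectors.
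\end{abstract}

\section{Introduction}

The nearly optimal robust estimator of a Gaussian covariance \cite{DKK16} rests on two facts. Quadratic forms in a Gaussian vector obey the Hanson--Wright inequality, and the Gaussian fourth moment is a known function of the covariance. Novikov \cite{Nov25} showed that elliptical symmetry can replace the second fact. This leaves the question of what the first fact achieves by itself.

For \emph{linear} forms the corresponding question has an answer. Talagrand's comparison theorem bounds every supremum of linear forms in a sub-Gaussian vector by its Gaussian counterpart. Diakonikolas, Hopkins, Pensia and Tiegel \cite{DHPT25} deduced that sub-Gaussian moments are certifiable in sum-of-squares, which gives robust covariance estimation in spectral norm. The Frobenius norm requires control of all \emph{quadratic} forms. There the known certificates come from additional structure, such as independent coordinates or a Poincar\'e inequality \cite{KSt17,BK20}. Talagrand's argument does not extend, because it relies on the majorizing measure theorem, and generic chaining does not describe the suprema of Gaussian quadratic forms \cite[Chapter 15]{Tal21}.

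We prove that the comparison theorem nevertheless holds for quadratic forms: up to a constant, the Gaussian is the worst Hanson--Wright distribution. We use it to settle the trade-off between error and sample size for efficient robust covariance estimation over this class, with the lower bound in the statistical query model.

\subsection{Problem Set-Up}

We work in the strong contamination model.

\begin{definition}
Points $z_1,\dots,z_n$ form an \emph{$\e$-corruption} of a sample $x_1,\dots,x_n$ if $z_i=x_i$ for at least $(1-\e)n$ indices. The other points may depend arbitrarily on the sample.
\end{definition}

\begin{definition}
A random vector $x$ with mean $\mu$ is \emph{$\sigma$-sub-Gaussian} if $\E e^{\iprod{u,x-\mu}}\le e^{\sigma^2\norm u^2/2}$ for all $u$. For random matrices we use the inner product $\iprod{A,B}=\Tr(A^\top B)$.
\end{definition}

Up to a constant factor in $\sigma$, this is equivalent to $\norm{\iprod{u,x-\mu}}_{L^p}\le\sigma\sqrt p\norm u$ for all $p\ge2$ \cite[Proposition 2.5.2]{Ver18}.

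\begin{definition}\label{def:hw}
Let $H\ge1$. A random vector $x\in\R^d$ with mean $\mu$ and covariance $\Sigma\succ0$ is \emph{$H$-Hanson--Wright} if $z=\Sigma^{-1/2}(x-\mu)$ satisfies, for all symmetric $A$ and all $p\ge2$,
\[
\norm{z^\top Az-\Tr A}_{L^p}\le H\big(\sqrt p\,\normf A+p\norm A\big).
\]
\end{definition}

This is the moment form of the tail bound used in \cite{Nov25}. Taking $A=uu^\top$ shows that $z$ is $O(\sqrt H)$-sub-Gaussian. The property holds with $H=O(1)$ if $z$ has independent $O(1)$-sub-Gaussian coordinates \cite{RV13}, or if convex Lipschitz functions of $z$ have sub-Gaussian concentration \cite{Ada15}. It is also preserved by arbitrary mixtures of isotropic distributions, so it imposes no smoothness or symmetry.

\paragraph{Error Metrics.} We measure the relative error $\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-\Id$ in the Frobenius norm $\normf\cdot$ or the spectral norm $\norm\cdot$. Neither measure depends on the choice of coordinates, and none of our covariance bounds depends on the condition number.

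\paragraph{Notation.} $\Sym$ is the space of symmetric $d\times d$ matrices, $d\ge2$, and $\norm\cdot_*$ is the nuclear norm. Isotropic means mean $0$ and covariance $\Id$. The vectors $g,g'$ are independent and standard Gaussian, and
\[
\Xi=gg^\top-g'g'^\top .
\]
By rotation invariance, $\Xi$ has the same law as $gg'^\top+g'g^\top$. When a distributional parameter is $O(1)$, the algorithm knows a bound on it, and other constants may depend on that bound. The letter $C$ denotes a sufficiently large constant. ``With high probability'' means with probability $1-O(d^{-10})$. Running times are in the usual model of real arithmetic with exactly solved convex programs.

\subsection{Results}

We start with the comparison theorem.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that every isotropic $H$-Hanson--Wright vector $x\in\R^d$ satisfies
\[
\E F(xx^\top-\Id)\le\E F(C_0H\,\Xi)\qquad\text{for every convex }F:\Sym\to\R.
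\]
Conversely, an isotropic vector that satisfies this inequality with $K\ge1$ in place of $C_0H$ is $O(K)$-Hanson--Wright.
\end{theorem}

The hypothesis concerns one quadratic form at a time, while the conclusion covers any supremum of them. The converse shows that the hypothesis cannot be weakened. Different choices of $F$ give the following.

\begin{corollary}\label{cor:main}
Let $x$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item Let $x_i$ and $g_i$ be independent copies of $x$ and $g$. For every seminorm $N$ on $\Sym$ and all $n,p\ge1$,
\[
\Big\lVert N\Big(\sum_{i=1}^n(x_ix_i^\top-\Id)\Big)\Big\rVert_{L^p}\le2C_0H\,\Big\lVert N\Big(\sum_{i=1}^n(g_ig_i^\top-\Id)\Big)\Big\rVert_{L^p}.
\]
\item For every even $t\ge2$, the polynomial $(2C_0Ht)^t\normf A^t-\E(x^\top Ax-\Tr A)^t$ in the entries of $A\in\Sym$ is a sum of squares.
\end{enumerate}
\end{corollary}

For $n=1$, the first part is a uniform Hanson--Wright inequality over an arbitrary family of matrices. The second part is the counterpart of the main theorem of \cite{DHPT25} for quadratic forms.

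\subsubsection{Applications for Robust Covariance Estimation}

The estimation results below assume that
\begin{equation}\label{eq:params}
0<\e\le1/C,\qquad t\text{ is even},\qquad 2\le t\le\log(1/\e),\qquad n\ge C\big(d^t\log d+d^2/\e^2\big).
\end{equation}

\begin{theorem}\label{thm:hw}
Assume \eqref{eq:params}, and let $\cD$ be any $O(1)$-Hanson--Wright distribution, with unknown mean and covariance $\Sigma$. There is an algorithm that, given $t$ and an $\e$-corruption of $n$ independent samples from $\cD$, runs in time $\poly(n)$ and with high probability outputs $\hat\Sigma$ such that
\[
\normf{\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-\Id}\le O(t\,\e^{1-1/t}).
\]
\end{theorem}

To our knowledge, the best dimension-free Frobenius error previously achievable over this class by an efficient algorithm was $O(\sqrt\e)$. That is the case $t=2$, which uses only the variance of quadratic forms. The largest admissible $t$ gives $O(\e\log(1/\e))$. No estimator does better on this class: moving mass $\e/4$ of one coordinate of $\cN(0,\Id)$ to $\pm\sqrt{\log(1/\e)}$ leaves the coordinates independent and $O(1)$-sub-Gaussian, and changes a variance by $\Omega(\e\log(1/\e))$.

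For \emph{elliptical} Hanson--Wright distributions, \cite{Nov25} reaches this error in polynomial time when $\e\gtrsim\log(d)/\sqrt d$ and the effective rank is $\gtrsim\log d$. We need quasi-polynomial time, and the next theorem indicates that this cost is unavoidable without symmetry. A \emph{statistical query} algorithm of tolerance $\tau$ sees the distribution only through expectations of functions $f:\R^d\to[-1,1]$, reported within $\pm\tau$. This corresponds to about $1/\tau^2$ samples.

\begin{theorem}\label{thm:sq}
For each integer $t\ge2$ there is $c_t>0$ with the following property. Let $0<\e\le c_t$ and $0<\gamma<1/2$, and let $d$ be large enough in terms of $t,\e,\gamma$. Consider a statistical query algorithm that makes at most $\exp(d^{\gamma/t}/16)$ queries of tolerance $d^{-t/2+\gamma}$ to $(1-\e)\cD+\e\mathcal Q$. Then there are a log-concave $O(1)$-Hanson--Wright distribution $\cD$, a distribution $\mathcal Q$ and valid answers to the queries, such that with probability at least $0.9$ the output satisfies
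\[
\norm{\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-\Id}>c_t\,\e^{1-1/(t-1)}.
\]
The Hanson--Wright constant of $\cD$ is absolute.
\end{theorem}

Thus, for fixed $t$ and small $\e$, the error of Theorem~\ref{thm:hw} requires $d^{t-o(1)}$ samples in this model, and error $\e^{1-o(1)}$ is out of reach with $\poly(d/\e)$ resources.

If we assume only sub-Gaussianity, a dimension-free Frobenius bound is impossible. The mixture of $\cN(0,\Id)$ and $\cN(0,2\,\Id)$ with weights $1-\e/4$ and $\e/4$ can be corrupted into $\cN(0,\Id)$, so an error of order $\e$ in \emph{every} direction is unavoidable. We show that this is the only additional error.

\begin{theorem}\label{thm:subg}
In Theorem~\ref{thm:hw}, replace the Hanson--Wright property by the assumption that $\Sigma^{-1/2}x$ is $O(1)$-sub-Gaussian for $x\sim\cD$. Then there is a $\poly(n)$-time algorithm whose output satisfies, with high probability,
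\[
\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-\Id=E_1+E_2,\qquad\norm{E_1}\le O(\e),\qquad\normf{E_2}\le O(t\,\e^{1-1/t}).
\]
\end{theorem}

With $t=2$ and $\tilde O(d^2/\e^2)$ samples, all but $O(1/\e)$ eigenvalues of the error are $O(\e)$. The spectral bound of \cite{DHPT25} gives $O(\sqrt\e)$ at this sample size. For fixed even $q$ and $d\ge1/\e$, the choice $t=q$ gives error $O(\e d^{1/q})$ in the Schatten $q$-norm in polynomial time. This is optimal by the example above.

\subsubsection{Applications for Robust Scatter Matrix Estimation}

An elliptical vector has the form $\mu+\xi\Sigma^{1/2}z$, where $z$ is uniform on a sphere and $\xi>0$ is an arbitrary independent scalar. The sphere can be replaced by any Hanson--Wright distribution. The resulting vector need not have any moments.

\begin{corollary}\label{cor:scatter}
Assume \eqref{eq:params} and $\e\ge1/\sqrt d$. Let $\cD$ be the law of $\mu+\xi\Sigma^{1/2}z$, where $z$ is isotropic and $O(1)$-Hanson--Wright, $\xi>0$ is independent of $z$, $\Sigma\succ0$, and $\Tr\Sigma/\norm\Sigma\ge C$. There is an algorithm that, given $t$ and an $\e$-corruption of $n$ independent samples from $\cD$, runs in time $\poly(n)$ and outputs $\hat\Sigma$ such that with high probability, for some scalar $c>0$,
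\[
\normf{c\,\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-\Id}\le O(t\,\e^{1-1/t}).
\]
\end{corollary}

\section{Techniques}

The direct way to make the Hanson--Wright inequality uniform is a union bound, or its refinement by chaining. This can lose a factor of $d$. For example, the supremum of $x^\top Ax-\Tr A$ over $\norm A\le1$ is $\norm{xx^\top-\Id}_*$, whose expectation is at most $2d$. A net of this set has $e^{\Theta(d^2)}$ points, and the union bound gives $O(d^2)$. The tail bound does not see that $xx^\top$ has rank one, so we have to use this fact separately.

\paragraph{Splitting off a Bounded Matrix.} Every centered $1$-sub-Gaussian vector can be written as $x=\kappa\,\E[g\mid x]$ for a suitably coupled Gaussian $g$ and an absolute constant $\kappa$ \cite{vH25}. Hua, Song and Tudose \cite{HST26} observed that the coupling of maximal entropy has strongly log-concave conditional laws. In particular, $V=\Cov(g\mid x)\preceq\Id$. Our starting point is the resulting identity
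\[
xx^\top-\E xx^\top=\kappa^2\,\E[gg^\top-\Id\mid x]+Y,\qquad Y=\kappa^2(\E V-V).
\]
Jensen's inequality handles the first term. The second term is bounded in spectral norm, although $xx^\top$ itself has norm $\norm x^2$.

\paragraph{From Hanson--Wright to Sub-Gaussian.} If $x$ is Hanson--Wright, then $\iprod{Y,A}$ inherits the moment bound $\sqrt p\normf A+p\norm A$. Since $Y$ is bounded, the eigenvalues of $A$ above $\normf A/\sqrt p$ contribute only $O(\sqrt p\normf A)$. After they are removed, the term $p\norm A$ is no larger than the first. So $Y$ is a \emph{sub-Gaussian} matrix.

\paragraph{Bounded Sub-Gaussian Matrices.} Talagrand's theorem would now compare $Y$ with a matrix of independent Gaussian entries. That matrix is too large: it has nuclear norm of order $d^{3/2}$. The main step of the proof shows that a bounded sub-Gaussian matrix is dominated by the \emph{rank-one} matrix $gg'^\top$.

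Let $A$ maximize $\iprod{Y,A}$ over a finite set $T$. We observe $A$ through one noisy matrix-vector product $(g',\,2^kAg'+g)$, and draw a guess $A_k$ from the posterior. Let $I_k$ be the information that this observation carries about $A$. Then
\[
\sum_k2^{-k}I_k\le4\,\E\max_{A'\in T}g^\top A'g'.
\]
One product cannot locate $A$ in Frobenius norm. It does locate $A$ up to Frobenius error $2^{-k}\sqrt{I_k}$ \emph{plus a matrix of rank about $I_k$}. We chain along the guesses and keep only the singular values of $A_{k+1}-A_k$ below $2^{-k}$. Sub-Gaussianity bounds these parts. The discarded parts may be large individually, but their sum has only about $\sum_{k\le j}I_k$ singular values above $3\cdot2^{-j}$, for every $j$. Hence it has small nuclear norm, and $\norm Y\le1$ bounds its contribution.

\paragraph{Filtering.} A pseudo-expectation on $A$ defines a convex function $M\mapsto\pE\iprod{M,A}^t$, so Theorem~\ref{thm:main} transfers the Gaussian certificate. We combine the certificate with a filter. For sub-Gaussian distributions the filter scores a point $u$ by the \emph{distance} from $uu^\top-\Id$ to a ball in spectral norm. This lets it ignore the unknown term $Y$, at a cost of $O(\e)$ in spectral norm.

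\section{Related Work and Future Directions}

\subsection{Related Work}

See \cite{DK23} for background on filtering. Robust moment estimation from sum-of-squares certificates is due to \cite{KS17}, and the Frobenius version for certifiable quadratic forms is due to \cite{BK20}. Certificates are known for Poincar\'e distributions \cite{KSt17} and, for linear forms, for sub-Gaussian \cite{DHPT25} and log-concave \cite{Sto26} distributions. The use of a comparison theorem to obtain certificates comes from \cite{DHPT25}. Theorem~\ref{thm:sq} is an instance of the method of \cite{DKS17}, and similar bounds for sub-Gaussian distributions appear in \cite{DKK22,DHPT25}. We include its proof to match the exponent in Theorem~\ref{thm:hw}.

Suprema of quadratic forms have been studied for independent coordinates \cite{KMR14} and under convex concentration \cite{Ada15}. The latter work bounds the deviation of the supremum from its own mean. We are not aware of an earlier Gaussian comparison for arbitrary families of matrices under the Hanson--Wright property, or under convex concentration.

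Several tools in our proof are borrowed, and we reprove them in the form we need. Lemma~\ref{lem:tensor} is the tensorization argument of Liu \cite{Liu25} and van Handel \cite{vH25}. Lemma~\ref{lem:coupling} is the coupling of \cite{HST26}. Lemma~\ref{lem:channel} follows Zadik's proof of the majorizing measure theorem \cite{Zad26}, and Lemma~\ref{lem:posterior} specializes a standard bound for posterior samples \cite{Zha06}. Splitting a process into a chaining part and an $\ell_1$ part is the theme of the Bernoulli theorem \cite{BL14,Tal21}, for which Liu and Zadik \cite{LZ26} gave a proof through noisy channels. Proposition~\ref{prop:bounded} is a matrix result in the same spirit, with rank in place of the number of large coordinates.

\subsection{Future Directions}

We do not know whether Theorem~\ref{thm:main} extends to polynomials of higher degree. Our algorithm needs even $t$, while the lower bound holds for every integer $t\ge2$. It is also open which structural assumptions, other than ellipticity, avoid the lower bound.

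\appendix

\section{Coupling with a Gaussian}

\begin{fact}[Talagrand's comparison theorem; {\cite[Section 8.6]{Ver18}}]\label{fact:tal}
There is an absolute constant $\kappa$ such that, in every dimension, every centered $1$-sub-Gaussian vector $x$ and every finite set $T$ satisfy $\E\max_{a\in T}\iprod{a,x}\le\frac\kappa2\,\E\max_{a\in T}\iprod{a,g}$.
\end{fact}

The next lemma passes from maxima of linear functions to all convex functions.

\begin{lemma}\label{lem:tensor}
Let $X,X'\in\R^m$ be square-integrable, with independent copies $X_i,X_i'$. Suppose that for all $N$ and all finite nonempty $T\subset(\R^m)^N$,
\begin{equation}\label{eq:tensor}
\E\max_{a\in T}\frac1N\sum_{i=1}^N\iprod{a_i,X_i}\le\E\max_{a\in T}\frac1N\sum_{i=1}^N\iprod{a_i,X_i'}.
\end{equation}
Then $\E f(X)\le\E f(X')$ for every convex $f:\R^m\to\R$.
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $f(y)=\max_j(\iprod{a^j,y}+b_j)$ is a maximum of finitely many affine functions. Let $J(y)$ be the first maximizing index, let $\beta=\E b_{J(X)}$, and fix $\delta>0$. Call $(j_1,\dots,j_N)$ admissible if $\frac1N\sum_ib_{j_i}\ge\beta-\delta$, and let $T$ consist of the corresponding tuples $(a^{j_1},\dots,a^{j_N})$.

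Since $\iprod{a^j,y}\le f(y)-b_j$, the right side of \eqref{eq:tensor} is at most $\E f(X')-\beta+\delta$. By the law of large numbers, $(J(X_i))_i$ is admissible with probability $1-o(1)$ as $N\to\infty$. The complementary event contributes $o(1)$ to the left side, because all the averages are dominated by $\max_j\norm{a^j}\cdot\frac1N\sum_i\norm{X_i}$, which is bounded in $L^2$. So the left side is at least
\[
\E\iprod{a^{J(X)},X}-o(1)=\E f(X)-\beta-o(1).
\]
Let $N\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem:coupling}
Every centered $1$-sub-Gaussian vector $x$ can be coupled with $g\sim\cN(0,\Id)$ so that $x=\kappa\,\E[g\mid x]$ and $\Cov(g\mid x)\preceq\Id$ almost surely.
\end{lemma}

\begin{proof}
Put $y=x/\kappa$. Independent copies of $x$ concatenate to a $1$-sub-Gaussian vector. Fact~\ref{fact:tal} and Lemma~\ref{lem:tensor} therefore give $\E f(y)\le\E f(g/2)$ for convex $f$.

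Suppose first that $y$ takes finitely many values $y_1,\dots,y_m$, with probabilities $p_j>0$. For affine functions $\ell_1,\dots,\ell_m$ define
\[
\Phi(\ell)=\E\log\sum_je^{\ell_j(g)}-\sum_jp_j\ell_j(y_j),\qquad
R(\ell)=\E\max_j\ell_j(g)-\sum_jp_j\ell_j(y_j).
\]
As $g$ and $y$ are centered, $\Phi$ is unchanged when one affine function is added to all $\ell_j$. So we may restrict to $\ell_1=0$. We claim that then $R(\ell)>0$ for $\ell\ne0$. If all $\ell_j$ are constant, this holds because they are not all equal. Otherwise $f=\max_j\ell_j$ is not affine. Write $g$ as the sum of independent $\cN(0,\frac14\Id)$ and $\cN(0,\frac34\Id)$ vectors. The second has full support, so Jensen's inequality is strict, and
\[
\E f(g)>\E f(g/2)\ge\E f(y)\ge\sum_jp_j\ell_j(y_j).
\]
This proves the claim. Since $\Phi\ge R$, and $R$ is continuous and positively homogeneous, $\Phi$ attains its minimum.

At a minimizer put $\pi_j=e^{\ell_j}/\sum_ke^{\ell_k}$. Stationarity in the intercept and slope of $\ell_j$ gives $\E\pi_j(g)=p_j$ and $\E\pi_j(g)g=p_jy_j$. Given $g$, set $y=y_j$ with probability $\pi_j(g)$. Then $y$ has the correct law and $\E[g\mid y]=y$. The conditional density of $g$ given $y=y_j$ is proportional to $\exp(-\norm u^2/2+\log\pi_j(u))$, and $\log\pi_j$ is concave. By the Brascamp--Lieb inequality \cite{BL76}, such a density has covariance at most $\Id$.

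In general, let $y^{(m)}$ be the conditional expectations of $y$ on finite $\sigma$-algebras that increase to $\sigma(y)$. Then $y^{(m)}\to y$ almost surely, and $\kappa y^{(m)}$ is $1$-sub-Gaussian by Jensen's inequality. Couple each $y^{(m)}$ with $g$ as above and pass to a weakly convergent subsequence of the joint laws. For unit $u$ and bounded continuous $h\ge0$,
\[
\E\,h(y^{(m)})(g-y^{(m)})=0,\qquad\E\,h(y^{(m)})\big(\iprod{u,g-y^{(m)}}^2-1\big)\le0.
\]
Fourth moments are uniformly bounded, so both relations hold in the limit. They are equivalent to the two assertions.
\end{proof}

\begin{lemma}\label{lem:decomp}
Let $x$ be isotropic and $\sigma$-sub-Gaussian. Then $xx^\top-\Id=W+Y$, where $W,Y\in\Sym$ are centered functions of $x$ such that $\norm Y\le\kappa^2\sigma^2$ and
\[
\E F(W)\le\E F(\kappa^2\sigma^2\,\Xi)\qquad\text{for every convex }F.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:coupling} to $x/\sigma$, and let $V=\Cov(g\mid x)$. Then $xx^\top=\kappa^2\sigma^2(\E[gg^\top\mid x]-V)$. Subtracting expectations gives the decomposition with
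\[
W=\kappa^2\sigma^2\,\E[gg^\top-\Id\mid x],\qquad Y=\kappa^2\sigma^2(\E V-V).
\]
Both $V$ and $\E V$ lie between $0$ and $\Id$, which bounds $\norm Y$. If $g'$ is independent of $(x,g)$, then $W=\kappa^2\sigma^2\E[\Xi\mid x]$, and Jensen's inequality applies.
\end{proof}

\section{Bounded Sub-Gaussian Matrices}

\begin{proposition}\label{prop:bounded}
There is an absolute constant $C_1$ with the following property. If $Y\in\R^{d\times d}$ is centered and $1$-sub-Gaussian, and $\norm Y\le1$ almost surely, then $\E f(Y)\le\E f(C_1gg'^\top)$ for every convex $f$.
\end{proposition}

We write $I(\cdot\,;\cdot)$ for mutual information and $\mathrm{KL}$ for relative entropy. We need two lemmas about noisy observations.

\begin{lemma}\label{lem:channel}
Let $u$ be a random element of a finite set $U\subset\R^d$, independent of $g$. Then $I(u;su+g)$ is nondecreasing in $s\ge0$, and
\[
\sum_{k\in\mathbb Z}2^{-k}I(u;2^ku+g)\le4\,\E\max_{v\in U}\iprod{g,v}.
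\]
\end{lemma}

\begin{proof}
Let $m(s)=\E\norm{u-\E[u\mid su+g]}^2$. The I-MMSE formula \cite{GSV05} states that $I(u;su+g)=\int_0^sr\,m(r)\,dr$. This gives monotonicity. Since $\sum_{k:\,2^k\ge r}2^{-k}\le2/r$, the sum in the lemma is at most $2\int_0^\infty m(r)\,dr$.

For fixed $u$ and $g$, consider
\[
\psi(s)=\max_{v\in U}\Big(\iprod{g,v-u}-\frac s2\norm{v-u}^2\Big)\ge0.
\]
The first maximizer $\hat u_s$, in a fixed ordering of $U$, also maximizes $\iprod{su+g,v}-\frac s2\norm v^2$. So it is a function of $su+g$, and $m(s)\le\E\norm{\hat u_s-u}^2$. The function $\psi$ is piecewise affine with slope $-\frac12\norm{\hat u_s-u}^2$. Hence
\[
\int_0^\infty m(s)\,ds\le\E\int_0^\infty\norm{\hat u_s-u}^2ds\le2\,\E\psi(0)=2\,\E\max_{v\in U}\iprod{g,v}.\qedhere
\]
\end{proof}

For a matrix $M$ with singular values $\sigma_j$ and for $k\in\mathbb Z$, define
\[
\varphi_k(M)=\sum_j\min\{4^k\sigma_j^2,1\}=\min_L\big(\rank L+4^k\normf{M-L}^2\big).
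\]
The equality is the Eckart--Young theorem, and the minimum is attained when $L$ is the part of the singular value decomposition with $\sigma_j>2^{-k}$. The first expression shows that $\varphi_k\le\varphi_{k+1}$. The second shows that $\varphi_k(M-M')\le2\varphi_k(M)+2\varphi_k(M')$.

\begin{lemma}\label{lem:posterior}
Let $A$ be a random matrix with finitely many values, independent of $(g,g')$, and let $Z=(g',\,2^kAg'+g)$. Given $Z$, draw $A'$ from the conditional law of $A$, independently of $A$. Then $\E\varphi_k(A-A')\le10\,I(A;Z)$.
\end{lemma}

\begin{proof}
Let $\pi$ be the law of $A$, let $p(z\mid a)$ be the density of $Z$ given $A=a$, and let $p(z)$ be the density of $Z$. Put $b(a,a')=\int\sqrt{p(z\mid a)p(z\mid a')}\,dz$. Both
\[
P(a,a',z)=\frac{\pi(a)\pi(a')\,p(z\mid a)p(z\mid a')}{p(z)},\qquad
Q(a,a',z)=\frac{\pi(a)\pi(a')\sqrt{p(z\mid a)p(z\mid a')}}{b(a,a')}
\]
are probability densities, and $P$ is that of $(A,A',Z)$. The pairs $(A,Z)$ and $(A',Z)$ have the same law, so
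\[
0\le\mathrm{KL}(P\,\|\,Q)=I(A;Z)+\E\log b(A,A').
\]
Let $\sigma_j$ be the singular values of $a-a'$. Integrating first over the second component of $Z$ gives
\[
b(a,a')=\E\exp\big(-4^k\norm{(a-a')g'}^2/8\big)=\prod_j\big(1+4^k\sigma_j^2/4\big)^{-1/2}.
\]
Since $\log(1+s/4)\ge\min\{s,1\}/5$ for $s\ge0$, we get $-\log b(a,a')\ge\varphi_k(a-a')/10$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
It is enough to show, in every dimension and for every finite $T\subset\R^{d\times d}$, that
\begin{equation}\label{eq:goal}
\E\max_{A\in T}\iprod{Y,A}\le C_1\,\E\max_{A\in T}g^\top Ag'.
\end{equation}
Indeed, a block-diagonal matrix of independent copies of $Y$ satisfies the same hypotheses as $Y$. For block-diagonal test matrices, \eqref{eq:goal} is condition \eqref{eq:tensor} with $X=Y$ and $X'=C_1gg'^\top$.

\emph{Observations.} Let $A=A(Y)\in T$ be the first maximizer of $\iprod{Y,\cdot}$. For each $k\in\mathbb Z$ take fresh Gaussian vectors $g_k,g_k'$ and put $Z_k=(g_k',\,2^kAg_k'+g_k)$. Using fresh randomness, draw $A_k$ from the conditional law of $A$ given $Z_k$. Let $I_k=I(A;Z_k)$. Condition on $g_k'$ and apply Lemma~\ref{lem:channel} to $u=Ag_k'$. This shows that $I_k$ is nondecreasing and that
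\begin{equation}\label{eq:J}
J:=\sum_{k\in\mathbb Z}2^{-k}I_k\le4\,\E\max_{A'\in T}g^\top A'g'.
\end{equation}
By Lemma~\ref{lem:posterior}, $\E\varphi_k(A-A_k)\le10I_k$. Hence $\E\varphi_k(A_{k+1}-A_k)\le40I_{k+1}$. Write
\[
A_{k+1}-A_k=L_k+N_k,
\]
where $L_k$ carries the singular values larger than $2^{-k}$ and $N_k$ carries the rest. Then
\begin{equation}\label{eq:split}
\norm{N_k}\le2^{-k},\qquad\E\rank L_k+4^k\,\E\normf{N_k}^2\le40I_{k+1}.
\end{equation}
Fix $m$ so large that $2^m$ exceeds the spectral diameter of $T$, and define $R$ by
\[
A=A_{-m}+\sum_{k=-m}^{m-1}N_k+R.
\]

\emph{The chaining part.} Let $N$ be any random matrix with finitely many values, and let $s>0$. For an independent copy $\tilde N$ of $N$, sub-Gaussianity gives $\E\exp(s\iprod{Y,\tilde N}-s^2\normf{\tilde N}^2/2)\le1$. The variational inequality $\E_Ph\le\mathrm{KL}(P\,\|\,Q)+\log\E_Qe^h$, with $P$ the law of $(Y,N)$ and $Q$ the law of $(Y,\tilde N)$, yields
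\begin{equation}\label{eq:dv}
\E\iprod{Y,N}\le\frac1sI(Y;N)+\frac s2\,\E\normf N^2.
\end{equation}
Data processing along $Y\to A\to Z_k\to A_k$ gives $I(Y;A_k)\le I_k$. The matrix $N_k$ is a function of $A_k$ and $A_{k+1}$, which are conditionally independent given $Y$. So $I(Y;N_k)\le I_k+I_{k+1}\le2I_{k+1}$. By \eqref{eq:split} and \eqref{eq:dv} with $s=2^k$,
\[
\sum_k\E\iprod{Y,N_k}\le22\sum_k2^{-k}I_{k+1}\le44J.
\]
Also $I_{-m}\le2^{-m}J$, so \eqref{eq:dv} with $s=2^{-m/2}$ gives $\E\iprod{Y,A_{-m}}\le o(1)$ as $m\to\infty$.

\emph{The remainder.} For each $j$ with $-m\le j\le m$, telescoping gives
\[
R=(A-A_j)+\sum_{k=-m}^{j-1}L_k-\sum_{k=j}^{m-1}N_k.
\]
The last sum has spectral norm at most $2\cdot2^{-j}$. The matrix $A-A_j$ is within $2^{-j}$ in spectral norm of a matrix of rank at most $\varphi_j(A-A_j)$. So the number of singular values of $R$ that exceed $3\cdot2^{-j}$ is at most
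\[
r_j=\varphi_j(A-A_j)+\sum_{k=-m}^{j-1}\rank L_k,\qquad\text{where}\qquad\E r_j\le10I_j+40\sum_{k\le j}I_k.
\]
The identity for $j=-m$ also gives $\norm R\le3\cdot2^m$. Group the singular values into the intervals $(3\cdot2^{-j},6\cdot2^{-j}]$ for $-m<j\le m$, and the interval $[0,3\cdot2^{-m}]$. Then
\[
\E\norm R_*\le6\sum_j2^{-j}\,\E r_j+3d\,2^{-m}\le6(10J+80J)+3d\,2^{-m}.
\]

Since $\norm Y\le1$, we have $\iprod{Y,R}\le\norm R_*$. Adding the bounds and letting $m\to\infty$ gives $\E\iprod{Y,A}\le584J$. By \eqref{eq:J}, this proves \eqref{eq:goal} with $C_1=2336$.
\end{proof}

\section{Proof of the Comparison Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The classical Hanson--Wright inequality \cite{RV13} gives\begin{equation}\label{eq:gausshw}
\norm{\iprod{\Xi,A}}_{L^p}\le O\big(\sqrt p\normf A+p\norm A\big).
\end{equation}
Taking $F=|\iprod{\cdot,A}|^p$ proves the converse statement.

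For the direct statement, recall that $x$ is $O(\sqrt H)$-sub-Gaussian, and write $xx^\top-\Id=W+Y$ as in Lemma~\ref{lem:decomp}. Then $\norm Y\le O(H)$. Apply Definition~\ref{def:hw} to $W+Y$, and Lemma~\ref{lem:decomp} with \eqref{eq:gausshw} to $W$. The triangle inequality gives, for all $A\in\Sym$ and $p\ge2$,
\[
\norm{\iprod{Y,A}}_{L^p}\le O(H)\big(\sqrt p\normf A+p\norm A\big).
\]
Write $A=A'+A''$, where $A'$ carries the eigenvalues of absolute value above $\normf A/\sqrt p$. Then $\norm{A'}_*\le\sqrt p\normf A$ and $\norm{A''}\le\normf A/\sqrt p$. Use $|\iprod{Y,A'}|\le\norm Y\norm{A'}_*$ for the first part and the last display for the second. This gives
\[
\norm{\iprod{Y,A}}_{L^p}\le O(H)\sqrt p\,\normf A.
\]
The same bound holds for non-symmetric $A$, because $Y$ is symmetric. So $Y/O(H)$ satisfies the hypotheses of Proposition~\ref{prop:bounded}. We apply it to functions of the symmetric part of a matrix. The symmetric part of $gg'^\top$ has the law of $\Xi/2$, so $\E F(Y)\le\E F(O(H)\,\Xi)$ for every convex $F$.

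The function $s\mapsto\E F(s\Xi)$ is convex and even, hence nondecreasing for $s\ge0$. For a large enough $C_0$ we conclude that
\[
\E F(W+Y)\le\tfrac12\E F(2W)+\tfrac12\E F(2Y)\le\E F(C_0H\,\Xi).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}, part 1]
The function $N(\cdot)^p$ is convex. Using Theorem~\ref{thm:main} conditionally on the other summands, replace the terms $x_ix_i^\top-\Id$ one at a time by $C_0H\,\Xi_i$. Then write $\Xi_i=(g_ig_i^\top-\Id)-(g_i'g_i'^\top-\Id)$ and use the triangle inequality.
\end{proof}

\section{Sum-of-Squares Proofs}

Fix an even $t\ge2$. Let $\cP_t$ be the set of linear functionals $\pE$ on homogeneous degree-$t$ polynomials in the entries of $A\in\Sym$ that are nonnegative on squares and satisfy $\pE\normf A^t\le1$. This is a compact convex set with a semidefinite description of size $d^{O(t)}$. It contains evaluation at each point $A$ with $\normf A\le1$. For $\pE\in\cP_t$ put
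\[
\norm M_{\pE}=\big(\pE\iprod{M,A}^t\big)^{1/t}.
\]

\begin{lemma}\label{lem:seminorm}
The function $\norm\cdot_{\pE}$ is a seminorm on $\Sym$, and $\norm M_{\pE}\le\normf M$. For every $B\ne0$ there is $\pE'\in\cP_t$ such that $\norm{BMB^\top}_{\pE}=\norm B^2\norm M_{\pE'}$ for all $M$.
\end{lemma}

\begin{proof}
The second derivative of $M\mapsto\pE\iprod{M,A}^t$ in direction $M'$ is $t(t-1)\pE\iprod{M,A}^{t-2}\iprod{M',A}^2\ge0$. A nonnegative, even, convex function that is homogeneous of degree $t$ is the $t$-th power of a seminorm.

If $a\ge b\ge0$ are quadratic forms in $A$, then $a^{t/2}-b^{t/2}=(a-b)\sum_ja^jb^{t/2-1-j}$ is a sum of squares. With $a=\normf M^2\normf A^2$ and $b=\iprod{M,A}^2$, this gives the norm bound. With $a=\normf A^2$ and $b=\normf{B^\top AB}^2/\norm B^4$, it shows that $\pE'f=\pE f(B^\top AB/\norm B^2)$ belongs to $\cP_t$.
\end{proof}

\begin{lemma}\label{lem:cert}
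Suppose that $W\in\Sym$ satisfies $\E F(W)\le\E F(K\Xi)$ for all convex $F$. Then $\E\norm W_{\pE}^t\le(2Kt)^t\,\pE\normf A^t$ for all $\pE\in\cP_t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:seminorm} we may take $F=\norm\cdot_{\pE}^t$, so it suffices to treat $W=\Xi$ and $K=1$. As polynomials in $A$,
\[
\E\iprod{\Xi,A}^t=\E(2g'^\top Ag)^t=2^t(t-1)!!\,\E\norm{Ag}^t.
\]
For $m\ge2$, Gaussian integration by parts gives
\[
\E\norm{Ag}^{2m}=\E\Big[\normf A^2\norm{Ag}^{2m-2}+(2m-2)\norm{Ag}^{2m-4}\norm{A^2g}^2\Big].
\]
By Lagrange's identity, $\normf A^2\norm y^2-\norm{Ay}^2$ is a sum of squares in $(A,y)$. Substituting $y=Ag$ shows that $(2m-1)\normf A^2\,\E\norm{Ag}^{2m-2}-\E\norm{Ag}^{2m}$ is a sum of squares. Induction from $\E\norm{Ag}^2=\normf A^2$ gives $\pE\,\E\norm{Ag}^t\le(t-1)!!\,\pE\normf A^t$. Finally, $((t-1)!!)^2\le t^t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}, part 2]
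By Theorem~\ref{thm:main} and Lemma~\ref{lem:cert}, every $\pE\in\cP_t$ is nonnegative on the polynomial. Every functional that is nonnegative on squares is a positive multiple of an element of $\cP_t$. The cone of sums of squares is closed, so it contains the polynomial.
\end{proof}

\section{Stability and Filtering}

\begin{definition}\label{def:stable}
Vectors $x_1,\dots,x_n$, with $\bar\Sigma=\frac1n\sum_ix_ix_i^\top$, are \emph{$(\e,t,\rho,\lambda)$-stable} if the following hold.
\begin{enumerate}
\item $\bar\Sigma\preceq8\,\Id$, and $\sum_iw_ix_ix_i^\top\succeq\frac12\Id$ whenever $0\le w_i\le\frac1n$ and $\sum_iw_i\ge1-2\e$.
\item There are $Y_i\in\Sym$ with $\norm{Y_i}\le\rho$ such that $\frac1n\sum_i\norm{x_ix_i^\top-\bar\Sigma-Y_i}_{\pE}^t\le\lambda^t$ for all $\pE\in\cP_t$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:sample}
Let $x_1,\dots,x_n$ be independent copies of an isotropic $O(1)$-sub-Gaussian vector $x$. Let $t\ge2$ be even, $n\ge Cd^t\log d$ and $\e\le1/C$. With high probability, $\norm{\bar\Sigma-\Id}\le O(\sqrt{d/n})$ and the vectors are $(\e,t,O(1),O(t))$-stable. If $x$ is $O(1)$-Hanson--Wright, they are $(\e,t,0,O(t))$-stable.
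\end{lemma}

\begin{proof}
By \cite[Theorem 4.6.1]{Ver18}, for a fixed set $S$ of $m$ indices, with probability $1-2e^{-s}$,
\[
\Big\lVert\sum_{i\in S}(x_ix_i^\top-\Id)\Big\rVert\le O\big(\sqrt{m(d+s)}+d+s\big).
\]
Take $s=m\log(en/m)+10d$ and a union bound over all $S$ of size $m$. The case $m=n$ gives the bound on $\bar\Sigma-\Id$. The case $m=\lceil2n/C\rceil$ gives $\norm{\frac1n\sum_{i\in S}x_ix_i^\top}\le1/4$ for all such $S$. This implies condition 1, because the vector $(\frac1n-w_i)_i$ is an average of vectors $\frac1n\mathbf 1_S$ with $|S|\le m$. The case $m=1$ gives $\max_i\norm{x_i}^2\le O(d+\log n)$.

Write $x_ix_i^\top-\Id=W_i+Y_i$. In the sub-Gaussian case use Lemma~\ref{lem:decomp}, and in the Hanson--Wright case take $Y_i=0$ and use Theorem~\ref{thm:main}. In both cases Lemma~\ref{lem:cert} gives $\E\norm{W_i}_{\pE}^t\le O(t)^t$ for all $\pE\in\cP_t$. With high probability, $\normf{W_i}\le r=O(d+\log n)$ for all $i$.

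Let $\phi_i=W_i^{\otimes t/2}\,\mathbf 1[\normf{W_i}\le r]\in\R^{d^t}$, let $Q=\E\phi_i\phi_i^\top$, and let $\beta=10t\,r^t\log(d)/n$. The vectors $\psi_i=(Q+\beta\,\Id)^{-1/2}\phi_i$ satisfy $\E\psi_i\psi_i^\top\preceq\Id$ and $\norm{\psi_i}^2\le r^t/\beta$. By the matrix Chernoff bound \cite[Theorem 1.1]{Tro12}, $\frac1n\sum_i\psi_i\psi_i^\top\preceq8\,\Id$ except with probability $d^te^{-n\beta/r^t}\le d^{-10}$. On this event,
\[
\frac1n\sum_i\phi_i\phi_i^\top\preceq8(Q+\beta\,\Id).
\]
Pair both sides with $\pE[A^{\otimes t/2}(A^{\otimes t/2})^\top]$, which is positive semidefinite and has trace at most $1$. Simultaneously for all $\pE\in\cP_t$, we get $\frac1n\sum_i\norm{W_i}_{\pE}^t\le O(t)^t+8\beta$. Moreover,
\[
\beta^{1/t}\le O(d+\log n)\big(\log(d)/n\big)^{1/t}\le O\big(1+n^{-1/(2t)}\log n\big)\le O(t).
\]
Changing the center from $\Id$ to $\bar\Sigma$ adds at most $\normf{\bar\Sigma-\Id}\le O(d/\sqrt n)\le O(1)$ to $\lambda$.
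\end{proof}

\begin{algorithm}[Filtering]\label{alg:filter}
The input is $z_1,\dots,z_n$ and $t,\rho,\lambda$. Start with $w_i=1/n$ and repeat the following.
\begin{enumerate}
\item Put $p_i=w_i/\sum_jw_j$, $\hat\Sigma=\sum_ip_iz_iz_i^\top$ and $u_i=\hat\Sigma^{-1/2}z_i$.
\item Define the scores $\tau_i(\pE)=\min\{\norm{u_iu_i^\top-\Id-Y}_{\pE}^t:Y\in\Sym,\ \norm Y\le3\rho\}$. Find $\pE\in\cP_t$ that maximizes $\sum_ip_i\tau_i(\pE)$, and call the maximum $\Lambda^t$.
\item If $\Lambda\le32\lambda$, return $\hat\Sigma$. Otherwise multiply each nonzero $w_i$ by $1-\tau_i(\pE)/\tau_{\max}$, where $\tau_{\max}$ is the largest score of a point with nonzero weight.
\end{enumerate}
\end{algorithm}

Evaluating a score is a convex minimization. Each score is a minimum of linear functions of $\pE$, so step 2 is a concave maximization over $\cP_t$. Every round sets a weight to zero, so the running time is $\poly(n,d^t)$.

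\begin{theorem}\label{thm:filter}
Let $x_1,\dots,x_n$ be $(\e,t,\rho,\lambda)$-stable, where $\e\le2^{-10}$ and $\e\rho+\e^{1-1/t}\lambda\le2^{-9}$. Let $T$ be invertible, and let $z_1,\dots,z_n$ be an $\e$-corruption of $Tx_1,\dots,Tx_n$. Then the output of Algorithm~\ref{alg:filter} satisfies $\frac12\Id\preceq T^{-1}\hat\Sigma T^{-\top}\preceq16\,\Id$ and
\[
T^{-1}\hat\Sigma T^{-\top}-\bar\Sigma=E_1+E_2,\qquad\norm{E_1}\le O(\e\rho),\qquad\normf{E_2}\le O(\e^{1-1/t}\lambda).
\]
\end{theorem}

\begin{proof}
Let $G$ be the set of uncorrupted indices. We show that in every round
\begin{equation}\label{eq:inv}
\sum_{i\in G}\big(\tfrac1n-w_i\big)\le\sum_{i\notin G}\big(\tfrac1n-w_i\big).
\end{equation}
This holds at the start. Suppose that it holds in the current round. Let $w_i'=w_i\mathbf 1[i\in G]$ and $m=\sum_iw_i'$. Then $m\ge1-2\e$, so condition 1 gives $\hat\Sigma\succeq\frac12TT^\top$. Hence $B=\hat\Sigma^{-1/2}T$ satisfies $\norm B^2\le2$, and $u_i=Bx_i$ for $i\in G$.

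\emph{The current error.} Put $D=B\bar\Sigma B^\top-\Id$. Using $\sum_ip_i(u_iu_i^\top-\Id)=0$ and $\sum_i(x_ix_i^\top-\bar\Sigma)=0$, we obtain
\[
mD=\sum_i\big(\tfrac1n-w_i'\big)B(x_ix_i^\top-\bar\Sigma)B^\top-\sum_i(p_i-w_i')(u_iu_i^\top-\Id).
\]
The coefficients in the two sums lie in $[0,\frac1n]$ and $[0,p_i]$ respectively, and each family sums to $1-m\le2\e$. Fix $A\in\Sym$ with $\normf A=1$, and let $\pE_A\in\cP_t$ be evaluation at $A$. Then
\begin{align*}
|\iprod{B(x_ix_i^\top-\bar\Sigma)B^\top,A}|&\le2\rho\norm A_*+|\iprod{x_ix_i^\top-\bar\Sigma-Y_i,B^\top AB}|,\\
|\iprod{u_iu_i^\top-\Id,A}|&\le3\rho\norm A_*+\tau_i(\pE_A)^{1/t}.
\end{align*}
Apply H\"older's inequality, with condition 2 and $\normf{B^\top AB}\le2$ for the first sum, and the definition of $\Lambda$ for the second. Since $m\ge1/2$, for all $A\in\Sym$ we get
\[
\iprod{D,A}\le20\e\rho\norm A_*+4\e^{1-1/t}(\Lambda+2\lambda)\normf A.
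\]
The right side is the support function of the Minkowski sum of a spectral ball and a Frobenius ball. Therefore
\begin{equation}\label{eq:D}
D=D_1+D_2,\qquad\norm{D_1}\le20\e\rho,\qquad\normf{D_2}\le4\e^{1-1/t}(\Lambda+2\lambda).
\end{equation}

\emph{Progress.} Suppose that $\Lambda>32\lambda$. For $i\in G$, the matrix $Y=BY_iB^\top+D_1$ has norm at most $3\rho$, and
\[
u_iu_i^\top-\Id-Y=B(x_ix_i^\top-\bar\Sigma-Y_i)B^\top+D_2.
\]
We have $p_i\le2/n$ and $4\e^{1-1/t}\le1/8$. By Lemma~\ref{lem:seminorm}, condition 2 and Minkowski's inequality,
\[
\Big(\sum_{i\in G}p_i\tau_i(\pE)\Big)^{1/t}\le2^{1/t}\cdot2\lambda+\frac{\Lambda+2\lambda}8\le\frac\Lambda4.
\]
So the uncorrupted points carry less than half of the weighted score. They lose less weight than the corrupted points do, and \eqref{eq:inv} is preserved.

\emph{Termination.} In the last round $\Lambda\le32\lambda$, so \eqref{eq:D} gives $\norm D\le1/2$. Thus $B\bar\Sigma B^\top\succeq\frac12\Id$, and $T^{-1}\hat\Sigma T^{-\top}=B^{-1}B^{-\top}\preceq2\bar\Sigma\preceq16\,\Id$. Finally, $T^{-1}\hat\Sigma T^{-\top}-\bar\Sigma=-B^{-1}DB^{-\top}$, so we can take $E_j=-B^{-1}D_jB^{-\top}$.
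\end{proof}

\section{Applications}

We remove the location by taking differences of disjoint pairs of samples. This halves $n$ and at most triples $\e$, which affects only the constants. The next lemma shows that it preserves our assumptions.

\begin{lemma}\label{lem:pairs}
Let $z,z'$ be independent, isotropic and $O(1)$-Hanson--Wright. Let $(a,b)$ be independent of them, with $a^2+b^2=1$. Then $y=az-bz'$ is isotropic and $O(1)$-Hanson--Wright. The same holds with ``sub-Gaussian'' in place of ``Hanson--Wright''.
\end{lemma}

\begin{proof}
Condition on $(a,b)$. Isotropy and the sub-Gaussian statement are immediate. For quadratic forms,
\[
y^\top Ay-\Tr A=a^2(z^\top Az-\Tr A)+b^2(z'^\top Az'-\Tr A)-2ab\,z^\top Az'.
\]
Since $z$ is sub-Gaussian, $\norm{z^\top Az'}_{L^p}\le O(\sqrt p)\,\norm{z'^\top A^2z'}_{L^p}^{1/2}$. Definition~\ref{def:hw} for $A^2$, together with $\normf{A^2}\le\norm A\normf A$, bounds the last factor by $O(\normf A+\sqrt p\norm A)$.
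\end{proof}

\subsection{Robust Covariance Estimation}

\begin{proof}[Proof of Theorems~\ref{thm:hw} and~\ref{thm:subg}]
Divide the differences by $\sqrt2$. By Lemma~\ref{lem:pairs}, the clean points are then $\Sigma^{1/2}x_i$, where the $x_i$ are independent and isotropic and satisfy the assumption of the theorem. By Lemma~\ref{lem:sample} they are stable with $\lambda=O(t)$, where $\rho=0$ in Theorem~\ref{thm:hw} and $\rho=O(1)$ in Theorem~\ref{thm:subg}. As $t\e^{1-1/t}\le\sqrt\e\log(1/\e)$ is small, Theorem~\ref{thm:filter} applies with $T=\Sigma^{1/2}$. Replacing $\bar\Sigma$ by $\Id$ adds $O(d/\sqrt n)\le O(\e)$ to the Frobenius error. The running time is $\poly(n)$ because $d^t\le n$.
\end{proof}

\subsection{Robust Scatter Matrix Estimation}

\begin{proof}[Proof of Corollary~\ref{cor:scatter}]
As in \cite{Nov25}, we project the points onto a sphere, precondition, and project again. Both stages use the same sample.

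By Lemma~\ref{lem:pairs}, the clean differences are positive multiples of $\Sigma^{1/2}y_i$, where the $y_i$ are independent, isotropic and $O(1)$-Hanson--Wright. By Lemma~\ref{lem:sample}, with high probability they satisfy condition 1 of Definition~\ref{def:stable} for a small constant corruption rate, $\normf{\frac1n\sum_iy_iy_i^\top-\Id}\le O(\e)$, and
\begin{equation}\label{eq:y}
\frac1n\sum_i\norm{y_iy_i^\top-\Id}_{\pE}^s\le O(s)^s\qquad\text{for }s\in\{2,t\}\text{ and all }\pE\in\cP_s.
\end{equation}
The rest of the argument is deterministic.

Let $M$ be invertible with $\normf M^2=d$. Put $q_i=\norm{My_i}^2/d-1=\iprod{y_iy_i^\top-\Id,M^\top M}/d$. Let $\theta_i$ be the point of $[\frac12,2]$ nearest to $1/(1+q_i)$, so that $|\theta_i-1|\le2|q_i|$, and put $x_i=\sqrt{2\theta_i}\,y_i$. The vectors $x_i$ also satisfy condition 1. If $|q_i|\le1/2$, the projection of $My_i$ onto the sphere of radius $\sqrt d$ equals $Mx_i/\sqrt2$. We count the other indices as corrupted. By \eqref{eq:y},
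\begin{equation}\label{eq:q}
\Big(\frac1n\sum_iq_i^s\Big)^{1/s}\le O(s)\,\frac{\normf{M^\top M}}d\le O(s)\,\frac{\norm M}{\sqrt d}\qquad\text{for }s\in\{2,t\}.
\end{equation}
In particular, those indices form a fraction $O(\norm M^2/d)$ of the sample.

\emph{First stage.} Project the differences onto the sphere. This corresponds to $M\propto\Sigma^{1/2}$, for which $\norm M^2/d=\norm\Sigma/\Tr\Sigma\le1/C$. With $\bar\Sigma=\frac1n\sum_ix_ix_i^\top$, we have
\[
x_ix_i^\top-\bar\Sigma=2\theta_i(y_iy_i^\top-\Id)+(2\theta_i\Id-\bar\Sigma).
\]
So condition 2 holds for $t=2$ with $\rho=8$ and $\lambda=O(1)$. Theorem~\ref{thm:filter} gives $\hat\Sigma_1$ such that $\Sigma^{-1/2}\hat\Sigma_1\Sigma^{-1/2}$ has condition number at most $32$.

\emph{Second stage.} Multiply the differences by $\hat\Sigma_1^{-1/2}$ and project them. Now $M\propto\hat\Sigma_1^{-1/2}\Sigma^{1/2}$ and $\norm M^2\le32$, so the corruption rate is $O(\e+1/d)=O(\e)$. Define $\theta_i,x_i,\bar\Sigma$ for this $M$. Then
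\[
\norm{x_ix_i^\top-2\,\Id}_{\pE}\le4\norm{y_iy_i^\top-\Id}_{\pE}+4\sqrt d\,|q_i|.
\]
By \eqref{eq:y} and \eqref{eq:q}, condition 2 holds with $\rho=0$ and $\lambda=O(t)$; moving the center from $2\,\Id$ to the average $\bar\Sigma$ at most doubles $\lambda$. Theorem~\ref{thm:filter} gives $\hat\Sigma_2$ with $\normf{2M^{-1}\hat\Sigma_2M^{-\top}-\bar\Sigma}\le O(t\e^{1-1/t})$.

Let $c'=\frac2n\sum_i\theta_i\in[1,4]$. For $\normf A=1$, the Cauchy--Schwarz inequality and the case $s=2$ of \eqref{eq:y} and \eqref{eq:q} give
\[
\iprod{\bar\Sigma-c'\Id,A}=\frac2n\sum_i\iprod{y_iy_i^\top-\Id,A}+\frac2n\sum_i(\theta_i-1)\iprod{y_iy_i^\top-\Id,A}\le O(\e+1/\sqrt d)=O(\e).
\]
Output $\hat\Sigma=\hat\Sigma_1^{1/2}\hat\Sigma_2\hat\Sigma_1^{1/2}$. The matrix $\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}$ is a positive multiple of $M^{-1}\hat\Sigma_2M^{-\top}$, which completes the proof.
\end{proof}

\section{Statistical Query Lower Bound}

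\begin{proof}[Proof of Theorem~\ref{thm:sq}]
\emph{Matching moments.} Let $\phi$ be the density of $\cN(0,1)$. Fix smooth functions $\psi_0,\dots,\psi_{2t-1}$ supported in $[-1,1]$ with $\int\psi_j(s)s^l\,ds=\mathbf 1[j=l]$ for $0\le l\le2t-1$. Let $c>0$ be small in terms of $t$, suppose that $\e\le c$, and put $r=(c/\e)^{1/(2t-2)}\ge1$. Let $b$ be the density of $\frac12\cN(r,1)+\frac12\cN(-r,1)$, and define
\[
a=\phi-\frac\e{1-\e}\sum_{j=0}^{2t-1}\psi_j\int s^j\big(b(s)-\phi(s)\big)\,ds.
\]
The integrals vanish for odd $j$ and for $j=0$, and the others are $O_t(r^{2t-2})$. So $a/\phi-1$ and its first two derivatives are $O_t(c)$. For small $c$, it follows that $a$ is a log-concave probability density with $a\le2\phi$. It has mean $0$ and variance $1-\delta$, where
\[
\delta=\frac{\e r^2}{1-\e}\in\big[c\,\e^{1-1/(t-1)},\tfrac12\big].
\]
By construction, $p=(1-\e)a+\e b$ has the same first $2t-1$ moments as $\phi$. Hence $p/\phi-1=\sum_{j\ge2t}\alpha_jh_j$ in the orthonormal Hermite basis. The sum $\chi=\sum_j\alpha_j^2$ is finite and does not depend on $d$.

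For a unit vector $v$, let $\cD_v$ have density $a$ along $v$ and be independently standard Gaussian on $v^\perp$. Define $\mathcal Q_v$ from $b$, and $P_v$ from $p$, in the same way. Then $P_v=(1-\e)\cD_v+\e\mathcal Q_v$. The distribution $\cD_v$ is log-concave, with covariance $\Sigma_v=\Id-\delta vv^\top$. In a suitable orthonormal basis its standardized coordinates are independent and $O(1)$-sub-Gaussian, so it is $O(1)$-Hanson--Wright \cite{RV13}.

\emph{Hiding the direction.} Two random unit vectors satisfy $|\iprod{v,v'}|>s$ with probability at most $2e^{-ds^2/2}$. So there is a set $V$ of $\lfloor\exp(d^{\gamma/t}/8)\rfloor$ unit vectors whose pairwise inner products are at most $d^{-1/2+\gamma/(2t)}$ in absolute value. Let $\ell_v=dP_v/d\cN(0,\Id)-1$. Then $\E\ell_v(g)^2=\chi$, and for distinct $v,v'\in V$,
\[
|\E\ell_v(g)\ell_{v'}(g)|=\Big|\sum_{j\ge2t}\alpha_j^2\iprod{v,v'}^j\Big|\le\chi\,d^{-t+\gamma}.
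\]
Let $\tau=d^{-t/2+\gamma}$, and suppose that a query $f$ has $|\E_{P_v}f-\E f(g)|>\tau$ for $k$ vectors $v\in V$. Summing the corresponding $\ell_v$ with suitable signs and applying the Cauchy--Schwarz inequality gives $k^2\tau^2\le\chi(k+k^2d^{-t+\gamma})$. Once $d^\gamma\ge2\chi$, this implies $k\le2\chi/\tau^2\le d^t$.

Fix the randomness of the algorithm, and answer each query by $\E f(g)$ whenever this answer is valid. For all but $d^t\exp(d^{\gamma/t}/16)$ vectors $v\in V$, the algorithm sees only these answers and returns the same $\hat\Sigma$. For distinct $v,v'\in V$ we have $\norm{\Sigma_v-\Sigma_{v'}}=\delta\sqrt{1-\iprod{v,v'}^2}>\delta/2$. So $\norm{\hat\Sigma-\Sigma_v}\le\delta/4$ for at most one $v$. Since $\Sigma_v\preceq\Id$, the relative spectral error is at least $\norm{\hat\Sigma-\Sigma_v}$. It therefore exceeds $\delta/4$ for a $1-o(1)$ fraction of $V$ as $d\to\infty$. Averaging over the randomness of the algorithm proves the theorem with $c_t=c/4$.
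\end{proof}

\end{document}
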